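# A linear upper bound for the Mahowald invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bredon–Löffler and Mahowald–Ravenel conjectured that the 2-primary Mahowald invariant of a class in the $k$-stem, $k>0$, lies in a stem at most $3k$. We prove the bounds $6k+6$ and $(4+o(1))k$. At an arbitrary prime our asymptotic constant is $p^2/(p-1)$, which is within $1/(p-1)$ of the best possible. These bounds come from a quantitative form of the Segal conjecture for $C_p$, valid for all connective spectra. In that generality the constant $p^2/(p-1)$ is optimal.

## 1. Introduction

Fix a prime $p$ and work $p$-locally. Let $P_{-N}$ be the stunted lens spectrum with one cell in each dimension $\ge -N$. By the theorems of Lin and Gunawardena [Lin, AGM], a nonzero class $\alpha\in\pi_kS$ has nonzero image in $\pi_k\Sigma P_{-N}$ for some least $N$. This image comes from the bottom cell. Its preimages there form the *Mahowald invariant*, or root invariant, $M(\alpha)\subset\pi_{k+N-1}S$. Write $|M(\alpha)|=k+N-1$.

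The basic quantitative question is how large this number can be.

**Conjecture** (Bredon–Löffler, Mahowald–Ravenel; see [BG], [MR], [HLSX, Conjecture 1.29]). *If $p=2$ and $k>0$, then $|M(\alpha)|\le 3k$.*

### Previous results

The lower bound $|M(\alpha)|\ge 2k$ is due to Jones [J] and, in equivariant form, to Bredon (see [BG]). Upper bounds were known in the following cases.

* The case $k=0$, $p=2$ was settled by Landweber [La] and Mahowald–Ravenel [MR].
* Mahowald–Ravenel and Sadofsky [MR, Sa] treated $v_1$-periodic families at primes $p\ge5$.
* Behrens [Be] and Zhang–Zhang [ZZ] computed most 2-primary cases with $k\le 26$.
* For the analogous problem in Ext over the Steenrod algebra, Bruner and Greenlees [BG] verified the conjecture in a finite range, and Bruner [Br] proved a weakened form.

Quigley [Qg] computed motivic and equivariant analogues for certain periodic families. To our knowledge, no linear upper bound for $|M(\alpha)|$ valid in all stems was known at any prime.

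### New results

**Theorem A.** *Let $0\ne\alpha\in\pi_kS$ with $k>0$. Then*
$$|M(\alpha)|\le \frac{p(p+1)}{p-1}\,(k+1)\qquad\text{and}\qquad |M(\alpha)|\le\Big(\frac{p^2}{p-1}+o(1)\Big)k,$$
*where the $o(1)$ term tends to zero as $k\to\infty$, uniformly in $\alpha$.*

By the equivariant description of $M$ in [BG], it follows that the geometric fixed point map $\pi^{C_2}_{k+n\sigma}S\to\pi_kS$ is 2-locally zero for $k>0$ and $n>5k+6$.

The invariant makes sense for any connective spectrum $X$. Let $\Delta\colon X\to (X^{\otimes p})^{tC_p}$ be the Tate diagonal. For $\alpha\in\pi_kX$, put
$$|M(\alpha)|=\inf\{m:\ \Delta(\alpha)\text{ is nonzero in }\pi_k(\tau_{\le m}X^{\otimes p})^{tC_p}\}.$$
For $X=S$ this agrees with the number above (§2). The Segal conjecture in the form [NS, Theorem III.1.7] says that $\Delta$ is a $p$-completion. The next theorem makes its injectivity quantitative.

**Theorem B.** *Let $X$ be connective and $\alpha\in\pi_kX$.*

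1. *If $\alpha$ has mod $p$ Adams filtration $s<\infty$, then $|M(\alpha)|\le \frac{p^2}{p-1}k+2ps$.*
2. *For each $\varepsilon>0$ there is a constant $C$, depending only on $p$ and $\varepsilon$, such that $\alpha\notin p^e\pi_kX$ implies*
$$|M(\alpha)|\le\Big(\frac{p^2}{p-1}+\varepsilon\Big)k+2pe+C.$$

**Theorem C.**

1. *Neither coefficient in Theorem B(2) can be lowered. For $p^i\in\pi_0H\mathbb Z_{(p)}$, and for $v_1^i$ in the connective Morava K-theory $k(1)$,*
$$\lim_{i\to\infty}\frac{|M(p^i)|}{i}=2p,\qquad \lim_{i\to\infty}\frac{|M(v_1^i)|}{|v_1^i|}=\frac{p^2}{p-1}.$$
2. *Let $v$ be a $v_n$-self map of a finite spectrum $Z$ of type $n\ge1$. For any maps $\iota\colon S^a\to Z$ and $q\colon Z\to S^b$, the classes $\alpha_i=qv^i\iota$ satisfy*
$$\liminf_{i\to\infty} \frac{|M(\alpha_i)|}{|\alpha_i|}\ge\frac{p^{n+1}-1}{p^n-1}.$$

Part (2) is a by-product, included for comparison with Theorem A. It is closely related to the equivariant self maps constructed in [BHLM]. Applying it to Adams' $v_1$-periodic family [Ad] gives
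$$p+1\ \le\ \limsup_{k\to\infty}\ \max_{0\neq\alpha\in\pi_kS}\frac{|M(\alpha)|}{k}\ \le\ p+1+\frac1{p-1}.$$

We do not prove the conjectured constant 3. Theorem C(1) shows that 4 is the correct constant for connective spectra in general, so a proof of the conjecture must use something more specific about the sphere.

### Method

We construct a *weight filtration* on $X$. For the sphere, its associated graded resembles the $E_1$-page of the May spectral sequence. The Tate diagonal multiplies weights by $p$. After attaching cells to its target, we show that it becomes the inclusion of a summand of a filtered spectrum. This gives the bound without any analysis of Adams differentials.

Our use of Bökstedt periodicity is inspired by Hahn and Wilson's proof of Lin's theorem [HW]; see also [Ni]. Totalizing Whitehead towers is a technique from [GIKR]. The finite complex argument in §6 is in the spirit of [HPS].

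## 2. Conventions

Write $H=H\mathbb F_p$ and $\lambda=p/(p-1)$. All group actions are Borel.

**Tate constructions.** The functor $(-)^{tC_p}$ is exact, is lax symmetric monoidal, and commutes with Postnikov limits. The Tate diagonal is natural and lax symmetric monoidal, and on suspension spectra it is induced by the diagonal. See [NS] for these facts.

The ring $K=\pi_*H^{tC_p}$ has basis $\mathcal B=\{t^i,ut^i: i\in\mathbb Z\}$, where $|t|=-2$ and $|u|=-1$. We have $u^2=0$ for odd $p$, and $u^2=t$ for $p=2$.

For $E$ bounded below and $z\in\pi_*E^{tC_p}$, let $\nu(z)\le\infty$ be the least $m$ such that $z$ is nonzero in $(\tau_{\le m}E)^{tC_p}$. Thus $\nu(z)\ge m$ if and only if $z$ lifts to $(\tau_{\ge m}E)^{tC_p}$. By definition, $|M(\alpha)|=\nu(\Delta\alpha)$.

To compare with the classical definition, recall that $E^{tC_p}=\lim_N E\otimes\Sigma P_{-N}$ for trivial actions [GM, §16]. For $m=k+N-1$, consider the maps
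$$\Sigma P_{-N}\longrightarrow \tau_{\le m}S\otimes\Sigma P_{-N}\longleftarrow(\tau_{\le m}S)^{tC_p}.$$
The first has $(k+1)$-connective fibre and the second has $(k-1)$-truncated fibre. Both are therefore injective on $\pi_k$, so the two definitions agree. Using $\Sigma_p$ in place of $C_p$ gives the same number, by transfer.

**Filtered spectra.** A filtered spectrum $A$ has terms $F^wA$, decreasing in the *weight* $w\in\mathbb Z$, and $\mathrm{gr}^wA=F^wA/F^{w+1}A$. We work with complete filtered spectra, meaning $\lim_wF^wA=0$. Tensor products and colimits are completed, which does not change $\mathrm{gr}$. Our filtrations are constant for $w\ll0$, and this constant value is the *underlying spectrum*. The shift $A(j)$ is defined by $F^wA(j)=F^{w-j}A$.

The Milnor sequence gives the following criterion:
$$\text{if }\pi_k\mathrm{gr}^{w'}A=0\text{ for all }w'\ge w,\text{ then }\pi_kF^wA=0.\tag{2.1}$$

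For a coalgebra $\Gamma$ and a comodule $L$, let $\Omega^\bullet(\Gamma;L)=\Gamma^{\otimes\bullet}\otimes L$ be the cosimplicial cobar construction. Put $\Omega^\bullet(\Gamma)=\Omega^\bullet(\Gamma;\mathbb F_p)$.

## 3. The weight filtration and its Frobenius

### 3.1. The filtration

Let $B^s=H^{\otimes(s+1)}$, which maps to $H$ by multiplication. Form the bicosimplicial $\mathbb E_\infty$-ring
$$C^{s,r}=H^{\otimes_{B^s}(r+1)}.$$
For connective $X$, define complete filtered spectra by
$$F^wW^s(X)=\mathrm{Tot}_{[r]}\ \tau_{\ge w}(C^{s,r}\otimes X),\qquad W(X)=\mathrm{Tot}_{[s]}\,W^s(X).$$
Then $\mathbb S^s=W^s(S)$ and $\mathbb S=W(S)$ are filtered $\mathbb E_\infty$-rings, and $W^s(X)$ and $W(X)$ are modules over them.

The fibre of $B^s\to H$ is 1-connective, so descent gives $F^0W^s(X)=B^s\otimes X$. Thus $F^0W^\bullet(X)$ is the Adams resolution of $X$, and $F^0W(X)=X^\wedge_p$. Put
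$$Q_wX=F^0W(X)/F^{w+1}W(X).$$
The *weight* $w(\alpha)\le\infty$ of $\alpha\in\pi_kX$ is the least $w$ such that $\alpha$ is nonzero in $\pi_kQ_wX$. The heart of the paper is the following result, proved in §5.

**Theorem D.** *For every connective $X$ and every $w\ge0$, the map $X\to Q_wX$ factors through the truncated Tate diagonal $X\to(\tau_{\le pw}X^{\otimes p})^{tC_p}$. In particular,*
$$|M(\alpha)|\le p\,w(\alpha).$$

We first compute the associated graded. Let $\Gamma=\bigotimes_{i\ge0}\Gamma_i$ be the Hopf algebra with
$$\Gamma_i=\Lambda(\tau_i)\otimes\mathbb F_p[\xi_{i+1}]\quad(p\text{ odd}),\qquad \Gamma_i=\mathbb F_2[\tau_i],\ \ \xi_{i+1}=\tau_i^2\quad(p=2).$$
All $\tau_i$ and $\xi_i$ are primitive. They have degrees $2p^i-1$ and $2p^i-2$ respectively, and both have weight $2p^i$. The *order* of a homogeneous element is its weight minus its degree.

Let $V=H_*X$, with $V_d$ placed in weight $d$.

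**Lemma 3.1.**

1. *There are isomorphisms $\pi_*\mathrm{gr}\,\mathbb S^\bullet\cong\Omega^\bullet(\Gamma)$ and $\pi_*\mathrm{gr}\,W^\bullet(X)\cong\Omega^\bullet(\Gamma)\otimes V$. Moreover, $\mathrm{gr}\,W(X)$ is the free $\mathrm{gr}\,\mathbb S$-module on a basis of $V$.*
2. *The $p$-th power map of $\pi_*C^{\bullet,\bullet}$ induces a Hopf algebra map $\mathrm{Fr}\colon\Gamma\to\Gamma$ carrying each $\Gamma_i$ isomorphically to $\Gamma_{i+1}$.*
3. *The maps $\pi_*F^w\mathbb S^1\to\pi_*B^1$ are injective.*

*Proof.* We have $C^{1,1}=\mathrm{THH}(\mathbb F_p)$. By Bökstedt's theorem [Bö], its homotopy is $\mathbb F_p[\mu]$ with $|\mu|=2$. Hence $\pi_*C^{1,\bullet}=\Omega^\bullet(\mathbb F_p[\mu])$, where $\mu$ is primitive for degree reasons.

As a coalgebra, $\mathbb F_p[\mu]$ is the tensor product of the subcoalgebras $D_i=\langle\mu^{jp^i}:0\le j<p\rangle$. Each $D_i$ is dual to a truncated polynomial algebra of height $p$, so its cobar cohomology is $\Gamma_i$, with cohomological degree equal to order. Since
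$$\pi_{w-r}\,\mathrm{gr}^wW^s(X)=H^r\big(\pi_w(C^{s,\bullet}\otimes X)\big),$$
we obtain $\pi_*\mathrm{gr}\,\mathbb S^1=\Gamma$ as a ring. The $p$-th power map carries $D_i$ isomorphically to $D_{i+1}$.

The ring $B^s$ is the $s$-fold tensor power of $B^1$ over $H$. Therefore $C^{s,r}$ is the $s$-fold tensor power of $C^{1,r}$ over $H$. By the Künneth theorem, $\pi_*\mathrm{gr}\,\mathbb S^\bullet$ is the cobar construction for some bialgebra structure on $\Gamma$, compatible with $\mathrm{Fr}$. The coproduct preserves weight and order, so $\tau_i$ is primitive. For odd $p$, the class $\xi_i$ is primitive because no $\tau_a\otimes\tau_b$ has weight $2p^i$.

The cosimplicial rings $C^{\bullet,0}$ and $C^{0,\bullet}$ are constant. Hence all the structure maps $H=C^{0,0}\to C^{s,r}$ are homotopic, and
$$\pi_*(C^{\bullet,\bullet}\otimes X)\cong\pi_*C^{\bullet,\bullet}\otimes V\tag{3.1}$$
as bicosimplicial modules, naturally in $X$. This completes (1) and (2).

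Finally, $\Gamma$ and the dual Steenrod algebra $\pi_*B^1$ have the same finite dimension in each degree. So the spectral sequence of the filtered spectrum $\mathbb S^1$ has no differentials. This proves (3). ∎

In weight $w$, the normalized complexes vanish in cosimplicial degrees above $w/2$, in both directions. All totalizations are therefore finite in each weight.

We record two consequences.

**(a)** The algebra $\Gamma$ is an associated graded of the dual Steenrod algebra. A class of degree $d>0$ has weight greater than $d$. The dual Steenrod algebra is one-dimensional in degrees $1$ and $2p-2$, and its generators there have leading terms $\tau_0$ and $\xi_1$, up to units.

**(b)** The ring $F^0\mathbb S/F^{2p}\mathbb S$ has homotopy only in degree zero. Indeed, in weights below $2p$ the normalized cobar complex of $\Gamma$ is spanned by the classes $[\tau_0|\cdots|\tau_0]$.

### 3.2. The filtered Frobenius

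Let $C_p$ act trivially on $C^{s,r}$, and define complete filtered spectra by
$$F^wT^s(X)=\mathrm{Tot}_{[r]}\big(\tau_{\ge w}(C^{s,r}\otimes X^{\otimes p})\big)^{tC_p},\qquad T(X)=\mathrm{Tot}_{[s]}\,T^s(X).$$
These are modules over the filtered $\mathbb E_\infty$-rings $T^s=T^s(S)$ and $T=T(S)$.

The $C_p$-module $V^{\otimes p}$ is the sum of a free module and a trivial module. The trivial summand is spanned by the classes $v^{\otimes p}$, for $v$ in a basis of $V$. The Tate cohomology of $V^{\otimes p}$ is therefore $K\otimes V'$, where $V'$ is a copy of $V$ with degrees and weights multiplied by $p$. We write $v'\in V'$ for the class of $v^{\otimes p}$.

Applying (3.1) to $X^{\otimes p}$ gives
$$\pi_*\mathrm{gr}\,T^\bullet(X)\cong K\otimes\Omega^\bullet(\Gamma)\otimes V'.\tag{3.2}$$
Here the filtration coming from $\mathrm{Tot}_{[r]}$ is the filtration by order in $\Gamma^{\otimes s}$.

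For an $\mathbb E_\infty$-ring $C$, multiplication gives an equivariant map
$$(\tau_{\ge w}(C\otimes X))^{\otimes p}\longrightarrow C\otimes X^{\otimes p}.$$
Its source is $pw$-connective. It therefore lifts to $\tau_{\ge pw}(C\otimes X^{\otimes p})$, naturally in $C$ and $w$. Applying the Tate construction, precomposing with $\Delta$, and totalizing gives compatible maps
$$\varphi\colon F^wW^\bullet(X)\longrightarrow F^{pw}T^\bullet(X).$$

Let $\chi\in K$ be the Euler class of the reduced real regular representation of $C_p$. It is a unit.

**Lemma 3.2.** *The induced map $\pi_*\mathrm{gr}^wW^s(X)\to\pi_*\mathrm{gr}^{pw}T^s(X)$ satisfies*
$$\varphi(\gamma\otimes v)=\chi^w\otimes\mathrm{Fr}(\gamma)\otimes v'+(\text{terms of higher order})$$
*for homogeneous $\gamma\in\Gamma^{\otimes s}$, up to a sign depending only on $w$.*

*Proof.* First fix $r$, and represent $z\otimes v\in\pi_w(C^{s,r}\otimes X)$ by a map from $S^w$. Its $p$-th tensor power gives an equivariant map
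$$(S^w)^{\otimes p}\longrightarrow\Sigma^{pw}H\pi_{pw}(C^{s,r}\otimes X^{\otimes p}).$$
This map is the Thom class multiplied by the invariant element $z^p\otimes v^{\otimes p}$. The Thom class restricts along the diagonal of $S^w$ to $\chi^w$. So on the $E_1$-terms of the spectral sequences for $\mathrm{Tot}_{[r]}$, the map is $z\otimes v\mapsto\chi^w\otimes z^p\otimes v'$. Both spectral sequences collapse at $E_2$, and their filtration is by order. ∎

## 4. Attaching cells to cancel $\Gamma_0$

We have $\Gamma=\Gamma_0\otimes\mathrm{Fr}(\Gamma)$. This section constructs modules that cancel the factor $\Gamma_0$.

Let $(A^\bullet,\mathbf k)$ be either $(\mathbb S^\bullet,\mathbb F_p)$ or $(T^\bullet,K)$, and put $A=\mathrm{Tot}\,A^\bullet$. In both cases,
$$\pi_*\mathrm{gr}\,A^\bullet=\mathbf k\otimes\Omega^\bullet(\Gamma),\qquad F^jA^0=0\ \text{ for }j>0.$$

For $j>0$, the first partial totalization of $F^jA^\bullet$ is thus $\Sigma^{-1}F^jA^1$. A class $\theta\in\pi_{d-1}F^jA$ therefore determines a cocycle
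$$[\theta]\in\pi_d\,\mathrm{gr}^jA^1\subset\mathbf k\otimes\Gamma.$$
Concretely, $\theta$ has a unique nullhomotopy in $F^jA^0$, and $[\theta]$ is the difference of its images under the two cofaces.

Let $A/\theta$ be the cofibre of $\theta\colon\Sigma^{d-1}A(j)\to A$. The nullhomotopy makes $A^0\otimes_AA/\theta$ free on $1$ and a class $b$ of degree $d$ and weight $j$. On associated graded homotopy,
$$d^0b-d^1b=\pm[\theta].\tag{4.1}$$

Let $J_\infty\theta$ be the free $\mathbb E_1$-$A$-algebra on the pointed module $A\to A/\theta$. It has the James filtration
$$A=J_0\theta\to J_1\theta\to\cdots,\qquad J_n\theta/J_{n-1}\theta\simeq\Sigma^{nd}A(nj).$$
This construction commutes with base change. After base change to $A^s$ it is the tensor algebra on $b$, filtered by powers of $b$.

For $0\le n\le\infty$, let $L_n\subset\Gamma_0$ be the span of the classes $\xi_1^i$ and $\tau_0\xi_1^i$ with $i\le n$. In particular, $L_\infty=\Gamma_0$.

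**Lemma 4.1.** *Suppose that $[\theta_0]=\tau_0$ and $[\theta_1]=\xi_1$, up to units of even degree in $\mathbf k$. Put $Y_n=A/\theta_0\otimes_AJ_n\theta_1$. Then*
$$\pi_*\mathrm{gr}(A^\bullet\otimes_AY_n)\cong\mathbf k\otimes\Omega^\bullet(\Gamma;L_n)$$
*as cosimplicial modules, and the unit corresponds to $1\in L_n$.*

*Proof.* Let $c$ and $b$ be the classes associated with $\theta_0$ and $\theta_1$. In each cosimplicial degree, the module is free on the images of $b^i$ and $cb^i$, for $i\le n$, under any vertex map. It is therefore the cobar construction of a comodule with this basis.

By (4.1), after rescaling by units, the coaction satisfies
$$c\mapsto\tau_0\otimes1+1\otimes c,\qquad b\mapsto\xi_1\otimes1+1\otimes b.$$
The coaction respects tensor products and the multiplication of $J_\infty\theta_1$. So $b^i\mapsto\xi_1^i$ and $cb^i\mapsto\tau_0\xi_1^i$ define a comodule isomorphism. ∎

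The module $Y_n$ has only finitely many cells below any given weight. Consequently, tensoring with $Y_n$ commutes with our totalizations in each weight.

## 5. Proof of Theorem D

**Step 1: the obstructions to lifting $u$ and $t$.** We have $\pi_*\mathrm{gr}^0T=K$ and $\mathrm{gr}^1T=0$. So $u$ defines a class in $\pi_{-1}(F^0T/F^2T)$.

The class $t$ lifts to $\pi_{-2}(F^0T/F^{2p}T)$. Indeed, this quotient is $(F^0\mathbb S/F^{2p}\mathbb S)^{tC_p}$. By §3.1(b) it receives a map from $H\mathbb Z^{tC_p}$, and $t$ is an integral class.

Taking boundaries gives classes
$$\theta_0=\partial u\in\pi_{-2}F^2T,\qquad\theta_1=\partial t\in\pi_{-3}F^{2p}T.$$
The first partial totalization is the fibre of $d^0-d^1$, regarded as a map to the normalized term of degree one. Apply this to the cofibre sequences defining the two boundaries. It shows that $[\theta_0]$ and $[\theta_1]$ are, up to sign, the classes $d^0u-d^1u$ modulo $F^3$ and $d^0t-d^1t$ modulo $F^{2p+1}$. This determines them, since $\pi_*\mathrm{gr}^jT^1$ injects into $\pi_*(F^0T^1/F^{j+1}T^1)$ by Lemma 3.1(3).

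Milnor's coaction formulas in $\pi_*(H\otimes H)^{tC_p}$ read
$$d^0u-d^1u=\sum_{i\ge0}\bar\tau_i\,t^{p^i},\qquad d^0t-d^1t=\sum_{i\ge1}\bar\xi_i\,t^{p^i}.$$
Here $\bar\tau_i$ and $\bar\xi_i$ are Milnor generators of degrees $2p^i-1$ and $2p^i-2$, with $\bar\xi_i=\bar\tau_{i-1}^2$ when $p=2$. By §3.1(a), up to nonzero scalars,
$$[\theta_0]=t\,\tau_0,\qquad[\theta_1]=t^p\,\xi_1.$$
Lemma 4.1 therefore applies to $Y=T/\theta_0\otimes_TJ_\infty\theta_1$.

**Step 2: lifting a basis of $K$ to $Y$.** By construction, $u$ lifts to a class $\tilde u\in\pi_{-1}F^0(T/\theta_0)$, and $t$ lifts to a class $\tilde t\in\pi_{-2}F^0J_\infty\theta_1$. Multiplication by $\tilde t$ is an equivalence on the associated graded, so $\tilde t$ is invertible by completeness.

The classes $1\otimes\tilde t^{\,i}$ and $\tilde u\otimes\tilde t^{\,i}$ give a lift $y_\kappa\in\pi_*F^0Y$ of each $\kappa\in\mathcal B\subset K=\pi_*\mathrm{gr}^0Y$. We have $y_1=1$.

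Multiplying $\varphi$ by these classes defines cosimplicial maps, compatible as $w$ varies:
$$\Psi\colon\bigoplus_{\kappa\in\mathcal B}\Sigma^{|\kappa|}F^wW^\bullet(X)\longrightarrow F^{pw}\big(T^\bullet(X)\otimes_TY\big).$$

**Step 3: the associated graded of $\Psi$.** By (3.2) and Lemma 4.1, the map induced by $\Psi$ from weight $w$ to weight $pw$ has the form
$$K\otimes\Omega^\bullet(\Gamma)\otimes V\longrightarrow K\otimes\Omega^\bullet(\Gamma;\Gamma_0)\otimes V'.\tag{5.1}$$
It is the $K$-linear extension of $\varphi$, followed by the inclusion of $1\in\Gamma_0$.

Both complexes are graded by total order, and only finitely many orders occur in each weight. By Lemma 3.2, the map (5.1) does not decrease order. Its order-preserving part is $\pm\chi^w\otimes\mathrm{Fr}\otimes(v\mapsto v')$. Now
$$\Omega^\bullet(\Gamma;\Gamma_0)=\Omega^\bullet(\Gamma_0;\Gamma_0)\otimes\Omega^\bullet(\mathrm{Fr}\,\Gamma),$$
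and the first factor has cohomology $\mathbb F_p$, generated by the unit. So the order-preserving part is a quasi-isomorphism. By induction over the finite filtration by order, so is (5.1).

The same decomposition shows that the target is acyclic in weights not divisible by $p$.

**Step 4: conclusion.** Totalizing and inducting on $w$, we see that $\Psi$ induces an equivalence
$$\bigoplus_{\kappa\in\mathcal B}\Sigma^{|\kappa|}Q_wX\ \xrightarrow{\ \simeq\ }\ F^0\big(T(X)\otimes_TY\big)\big/F^{pw+1}\big(T(X)\otimes_TY\big).$$
On the summand $\kappa=1$, this equivalence factors through
$$\varphi\colon Q_wX\longrightarrow F^0T(X)/F^{pw+1}T(X)=\mathrm{Tot}\big(\tau_{\le pw}(C^{\bullet,\bullet}\otimes X^{\otimes p})\big)^{tC_p}.$$
Hence this map $\varphi$ has a retraction.

By naturality for the unit maps $S\to C^{s,r}$, the composite of $\varphi$ with $X\to Q_wX$ factors through $X\to(\tau_{\le pw}X^{\otimes p})^{tC_p}$. Composing with the retraction proves the theorem. ∎

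## 6. Bounding the weight

Theorem B follows from Theorem D and the next two propositions, since $p\lambda=p^2/(p-1)$.

**Proposition 6.1.** *If $\alpha\in\pi_kX$ has Adams filtration $s$, then $w(\alpha)\le\lambda k+2s$.*

*Proof.* For $i\ge1$, the classes $\tau_i$ and $\xi_i$ have weight at most $\lambda$ times their degree. The same holds for the classes of $V$, since $X$ is connective.

The algebra $\Gamma$ is spanned by monomials in the $\tau_i$ and $\xi_i$ that contain $\tau_0$ at most once. The class $\tau_0$ has degree 1 and weight $2=\lambda+(2-\lambda)$. So a class of degree $k+j$ in $\Gamma^{\otimes j}\otimes V$ has weight at most
$$\lambda(k+j)+(2-\lambda)j=\lambda k+2j.$$

Suppose that $w>\lambda k+2s$. By (2.1), $\pi_{k+j}F^wW^j(X)=0$ for all $j\le s$. Hence $\pi_k$ of the $s$-th partial totalization of $F^wW^\bullet(X)$ vanishes. But $\alpha$ is nonzero in the $s$-th partial totalization of the Adams resolution $F^0W^\bullet(X)$. So $\alpha$ does not lift to $F^wW(X)$. ∎

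**Proposition 6.2.** *For each $\varepsilon>0$ there is a constant $C=C(p,\varepsilon)$ such that $\alpha\notin p^e\pi_kX$ implies $w(\alpha)\le(\lambda+\varepsilon)k+2e+C$.*

*Proof.* Tensor products of filtered objects in this proof are over $\mathbb S$.

The class $p$ lifts to $\theta_0\in\pi_0F^2\mathbb S$. By §3.1(b), the generator $\alpha_1\in\pi_{2p-3}S$, which is $\eta$ when $p=2$, lifts to $\theta_1\in\pi_{2p-3}F^{2p}\mathbb S$. Both $p$ and $\alpha_1$ have Adams filtration one. So $[\theta_0]=\tau_0$ and $[\theta_1]=\xi_1$ up to units, by §3.1(a).

Let $n=p^a-1$ and $\mathbb J=J_n\theta_1$. As coalgebras,
$$\Gamma=L_n\otimes\Gamma',\qquad\Gamma'=\mathbb F_p[\xi_1^{p^a}]\otimes\bigotimes_{i\ge1}\Gamma_i.$$
By Lemma 4.1, there is a spectral sequence from the cohomology of $\Omega^\bullet(\Gamma')$ to $\pi_*\mathrm{gr}(\mathbb J\otimes\mathbb S/\theta_0)$.

Choose $a$ so large that every generator $\gamma$ of $\Gamma'$ satisfies
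$$\mathrm{weight}(\gamma)\le(\lambda+\varepsilon)(\deg\gamma-1).$$
This is possible. The inequality holds with $\varepsilon=0$ for $\tau_i$ with $i\ge1$ and for $\xi_i$ with $i\ge2$. The remaining generator $\xi_1^{p^a}$ has weight exactly $\lambda$ times its degree.

The inequality then holds for every nonconstant monomial. A cobar class $[\gamma_1|\cdots|\gamma_s]$ contributes to homotopy degree $\sum(\deg\gamma_i-1)$. Therefore
$$\pi_k\mathrm{gr}^w(\mathbb J\otimes\mathbb S/\theta_0)=0\quad\text{for }w>(\lambda+\varepsilon)k.$$

Put $Z=W(X)\otimes\mathbb S/\theta_0^e$, whose underlying spectrum is $X/p^e$. The module $\mathbb S/\theta_0^e$ is built from the shifts $(\mathbb S/\theta_0)(2j)$ with $0\le j<e$. Using Lemma 3.1(1) and (2.1), we get
$$\pi_kF^w(\mathbb J\otimes Z)=0\quad\text{for }w>(\lambda+\varepsilon)k+2e.\tag{6.1}$$

The module $\mathbb J$ has finitely many cells, so it is dualizable. Let $\mathbb I$ be the fibre of the coevaluation $\mathbb S\to\mathbb J\otimes D\mathbb J$.

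The underlying spectrum of $\mathbb J$ is the $p$-completion of a nonzero finite spectrum $J$ with only even cells. The map $MU\to MU\otimes J\otimes DJ$ is thus split injective, and the fibre $I\to S$ of the coevaluation of $J$ becomes null after tensoring with $MU$. By the smash nilpotence theorem [DHS], the map $I^{\otimes f}\to S$ is null for some $f$. So $\mathbb I^{\otimes f}\otimes Z\to Z$ is null on underlying spectra.

The cofibre $\mathbb G$ of $\mathbb I^{\otimes f}\to\mathbb S$ is built from the modules $\mathbb J\otimes D\mathbb J\otimes\mathbb I^{\otimes j}$ with $j<f$. It is therefore built from finitely many shifts of $\mathbb J$. By (6.1), there is a constant $C$, independent of $X$ and $e$, such that
$$\pi_kF^w(\mathbb G\otimes Z)=0\quad\text{for }w>(\lambda+\varepsilon)k+2e+C.$$

For such $w$, every class in $\pi_kF^wZ$ lifts to $\mathbb I^{\otimes f}\otimes Z$, so it maps to zero in $\pi_k(X/p^e)$. Since $\alpha$ is nonzero in $\pi_k(X/p^e)$, it does not lift to $F^wW(X)$. ∎

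**Proof of Theorem A.** By the vanishing lines of Adams and Liulevicius [R, Theorem 3.4.5], the Adams filtration $s$ of $\alpha$ satisfies $(2p-2)s\le k+3$. Theorem B(1) gives
$$|M(\alpha)|\le\frac{p^2k+p(k+3)}{p-1}\le\frac{p(p+1)}{p-1}(k+1).$$
Burklund [Bu, Theorem 1.1] proved that $p^{e(k)}\pi_kS=0$ for $k>0$, for some function $e(k)=o(k)$. The second bound follows from Theorem B(2) with $e=e(k)$. ∎

## 7. Lower bounds

Let $E$ be a bounded below associative ring in the homotopy category of spectra with $C_p$-action. Then $\nu(zz')\ge\nu(z)+\nu(z')$. Hence the limit
$$\bar\nu(z)=\lim_{i}\nu(z^i)/i=\sup_i\nu(z^i)/i$$
exists, possibly infinite. We first show that it can be estimated after tensoring with $MU$.

We use the following form of the nilpotence theorem, due to Hopkins and Smith [Ma, Theorem 3.30]. There is a function $g(n)=o(n)$ such that, in any connective spectrum, a homotopy class of degree at most $n$ and Adams–Novikov filtration at least $g(n)$ is zero.

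Apply this to the $n$-fold suspension of the dual of an $n$-skeleton. We obtain:

$(*)$ If $U$ is connective of finite type and $U\to S$ has Adams–Novikov filtration at least $g(n)$, then $U\to\tau_{<n}S$ is null.

**Lemma 7.1.** *Let $z'$ be the image of $z\in\pi_*E^{tC_p}$ in $\pi_*(MU\otimes E)^{tC_p}$. If $\bar\nu(z')>0$, then $\bar\nu(z)\ge\bar\nu(z')$.*

*Proof.* By passing to powers, it suffices to show that $\nu(z')\ge m>0$ implies $\bar\nu(z)\ge m$.

Say $E$ is $(-c)$-connective, with $c\ge0$. Let $I$ be the fibre of $S\to MU$, and let $E'$ be the fibre of $E\to\tau_{<m}(MU\otimes E)$. There is a cofibre sequence
$$I\otimes E\to E'\to\tau_{\ge m}(MU\otimes E).$$
The class $z$ lifts to $(E')^{tC_p}$, so $z^N$ lifts along the multiplication map $(E')^{\otimes N}\to E$.

Regard $I\otimes E\to E'$ and $I\to S$ as increasing filtrations, with the sources in stage 0 and the targets in stages $\ge1$. Their $N$-th tensor powers are filtrations
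$$E'_0\to\cdots\to E'_N=(E')^{\otimes N},\qquad I_0\to\cdots\to I_N=S.$$
The map $E'_j\to E$ factors through $I_j\otimes E$.

Each map $I_j\to I_{j+1}$ with $j<N$ is null after tensoring with $MU$. To see this, note that $MU\otimes I\to MU$ is null, so as a filtered $MU$-module it splits into two summands. The first is concentrated in stage 0, and its shift map is null as a map of filtered modules. The second vanishes in stage 0. In the $N$-th tensor power, every summand containing the first factor has null shift map. The remaining summand vanishes below stage $N$.

Fix a small $\delta>0$, and put $f=\lceil\delta N\rceil$ and $n=m(N-f)-cf$. The map $I_{N-f}\to S$ has Adams–Novikov filtration at least $f$. By $(*)$, its composite to $\tau_{<n+c}S$ is null for large $N$. Hence $E'_{N-f}\to\tau_{<n}E$ is equivariantly null.

The quotient $E'_j/E'_{j-1}$ is $(mj-c(N-j))$-connective, so $E'_N/E'_{N-f}$ is $n$-connective. It follows that $E'_N\to\tau_{<n}E$ is null, and therefore $\nu(z^N)\ge n$. Let $N\to\infty$ and then $\delta\to0$. ∎

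### Passing to a valued field

Let $R$ be the commutative ring of even-degree homotopy of $MU^{tC_p}$ or of $(MU\otimes MU^{\otimes p})^{tC_p}$. In the two applications below, $R$ has a natural ring map to $\pi_*(MU\otimes E)^{tC_p}$.

Fix $\rho>1$. Give $R$ the seminorm $\|z\|=\rho^{-\nu(z)/2}$, where $\nu$ is computed in $(MU\otimes E)^{tC_p}$, taking the maximum over homogeneous components. This seminorm is submultiplicative, ultrametric, and bounded by 1.

By the spectral radius formula [Ber, Theorem 1.3.1],
$$\rho^{-\bar\nu(z)/2}=\sup|z|_L.\tag{7.1}$$
The supremum runs over norm-nonincreasing homomorphisms from $R$ to complete nonarchimedean fields $L$. We may assume that $L$ is algebraically closed and nontrivially valued.

Fix such a homomorphism. Let $G$ be the formal group law over $L$ coming from the first factor $MU$. Elements of $\pi_{2j}MU$ have absolute value at most $\rho^{-j}$. So $G$ makes the disc $\mathbb D=\{y\in L:|y|<\rho\}$ a group, with $|x-_Gy|=|x-y|$.

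The Euler class $t\in\pi_{-2}MU^{tC_p}$ is a unit, so $|t|=1$. It satisfies $[p]_G(t)=0$. It therefore generates a subgroup $\langle t\rangle\subset\mathbb D$ of order $p$, whose nonzero elements have absolute value 1.

**Proof of Theorem C(1).** Let $X=k(n)$ for $n=0$ or $1$, where $k(0)=H\mathbb Z_{(p)}$ and $v_0=p$. Choose a ring map $MU\to X$ whose formal group law has $p$-series $v_ny^{p^n}$. Take $E=X^{\otimes p}$ and the second choice of $R$. Let $v\in L$ be the image of $\Delta(v_n)$. We claim that
$$|v|\le\rho^{-p^{n+1}}.\tag{7.2}$$

Consider the ring map
$$MU\otimes MU\xrightarrow{\ \Delta\ }\big((MU\otimes MU)^{\otimes p}\big)^{tC_p}\longrightarrow(MU\otimes MU^{\otimes p})^{tC_p}.$$
It sends classes of degree $2j$ to classes with $\nu\ge2pj$. The two units of $MU\otimes MU$ give formal group laws $G'$ and $G''$ over $L$, together with a strict isomorphism $\psi\colon G'\to G''$. The coefficient of $y^{j+1}$ in $\psi$ has absolute value at most $\rho^{-pj}$. So $\psi$ is an isometry of the open disc of radius $\rho^p$.

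Elements of the kernel of $\pi_*MU\to\pi_*X$ have Tate diagonals of seminorm zero. Hence $[p]_{G''}(y)=vy^{p^n}$.

The law $G'$ is the image of the universal law under the Tate-valued Frobenius of $MU$. Quillen's formula for the power operation on an Euler class [Qn] says that
$$h(y)=y\prod_{j=1}^{p-1}\frac{y+_G[j]_G(t)}{[j]_G(t)}$$
is a homomorphism $G\to G'$. Thus $\ell=\psi\circ h$ converges on $\mathbb D$ and satisfies
$$|\ell(y)|=\prod_{a\in\langle t\rangle}|y-a|,\qquad \ell([p]_G(y))=v\,\ell(y)^{p^n}.$$

We may assume $v\ne0$. If $[p]_G(y)=t$ for some $y\in\mathbb D$, then $\ell(y)=0$. This forces $y\in\langle t\rangle$ and $[p]_G(y)=0$, a contradiction.

The series $[p]_G(y)-t$ therefore has no zero on $\mathbb D$, so it has constant absolute value 1 there. Hence $|[p]_G(y)|\le1$ on $\mathbb D$. For $1<|y|<\rho$ we get
$$|v|\,|y|^{p^{n+1}}=|\ell([p]_G(y))|\le1.$$
Letting $|y|\to\rho$ proves (7.2).

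By (7.1) and Lemma 7.1, $\lim_i|M(v_n^i)|/i\ge2p^{n+1}$. The reverse inequality follows from Theorem B(1) when $n=0$, and from Theorem B(2) with $e=1$ when $n=1$. ∎

**Proof of Theorem C(2).** Take $E=\mathrm{End}(Z)$ with trivial action, and the first choice of $R$. Let $v_j\in\pi_*MU$ be the coefficient of $y^{p^j}$ in the $p$-series.

After replacing $v$ by a power, we may assume that it induces $v_n^N$ on $K(n)$-homology and zero on $K(m)$-homology for all other $m\le\infty$. The classes $v_0,\dots,v_{n-1}$ and $v-v_n^N$ in $\pi_*(MU\otimes E)$ then vanish in every Morava K-theory. By [HS, Theorem 3] they are nilpotent. Since $v$ commutes with $v_n$, the binomial theorem gives $\bar\nu(v)\ge N\bar\nu(v_n)$ in $(MU\otimes E)^{tC_p}$.

The nilpotent classes $v_0,\dots,v_{n-1}$ vanish in $L$. So $[p]_G(y)=v_ny^{p^n}+\cdots$ over $L$. By translation, this series vanishes to order at least $p^n$ at each point of $\langle t\rangle$. It thus has at least $p^{n+1}$ zeros in the closed unit disc, counted with multiplicity.

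By Weierstrass preparation, some coefficient of index at least $p^{n+1}$ has maximal absolute value. Hence $|v_n|_L\le\rho^{1-p^{n+1}}$. By (7.1) and Lemma 7.1,
$$\bar\nu(v)\ge2N(p^{n+1}-1)\quad\text{in }E^{tC_p},$$
while $v$ has degree $2N(p^n-1)$. The ratio of $\bar\nu$ to degree is unchanged by taking powers, so the same bound on this ratio holds for the original $v$.

Finally, $\alpha_i$ is the image of $v^i$ under a fixed map $E\to S^{b-a}$. For the sphere, $\Delta$ is the unit map $S\to S^{tC_p}$. Therefore $|M(\alpha_i)|\ge\nu(v^i)+a-b$, and the result follows. ∎
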